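\documentclass[12pt]{amsart} \textwidth=14.5cm \oddsidemargin=1cm
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\hf}{\frac12}
\newcommand{\one}{\mathbf 1}
\newcommand{\vv}{\mathbf v}
\newcommand{\zz}{\mathbf z}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\WW}{\mathcal W}
\newcommand{\F}{\mathfrak F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sd}{\mathcal{SD}}
\newcommand{\hsd}{\widehat{\mathcal{SD}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\cf}[3]{\langle #1\,|\,#2\,|\,#3\rangle}
\newcommand{\num}[3]{\langle\!\langle #1\,|\,#2\,|\,#3\rangle\!\rangle}
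\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Quasifinite modules over reductive orbifolds]
{Quasifinite modules over reductive orbifolds and the super
$\WW_{1+\infty}$ algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a reductive group $G$ act on a simple vertex operator
superalgebra $V$. We prove that every irreducible quasifinite
$V^G$-module embeds in an irreducible $g$-twisted $V$-module, for
an element $g\in G$ which is unique up to conjugacy and need not be
semisimple. More precisely, we identify the category of quasifinite
$V^G$-modules with a category of equivariant families of twisted
$V$-modules over $G$. We also prove that the $V^G$-modules contained
in $V$ have the fusion rules of the representations of $G$. No
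rationality, cofiniteness or unitarity is assumed. For the super
$\WW_{1+\infty}$ algebra of central charge $l\in\N$ we deduce the
fusion ring conjectured by Cheng and Wang, and we list all
irreducible quasifinite modules.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many $\WW$ algebras are orbifolds, that is, algebras $V^G$ of fixed
points of a group $G$ in a simpler vertex algebra $V$. The group
often has positive dimension. The simple $\WW_{1+\infty}$ algebras
of central charge $l$ and $-l$ are the $\GL(l)$-invariants in $l$
pairs of $bc$ and of $\beta\gamma$ fields \cite{FKRW,KR2}. Taking both
kinds of fields gives the simple vertex superalgebra $V_l(\hsd)$
attached to differential operators on the super circle
\cite{AFMO,CW,CL}. Cheng and Wang \cite{CW} decomposed the Fock
space under $\GL(l)\times\hsd$. In Problems 4 and 5 at the end of
their paper they asked for all irreducible modules of $V_l(\hsd)$,
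and conjectured that its fusion ring is the representation ring of
$\GL(l)$. The same conjecture for $\WW_{1+\infty}$ goes back to
\cite{FKRW}.

Behind these questions lies the basic problem of orbifold theory:
to describe the representations of $V^G$ in terms of $V$ and $G$.
For a finite group, the answer expected since \cite{DVVV} is that
all irreducible $V^G$-modules are found inside twisted $V$-modules.
Dong, Ren and Xu \cite{DRX} proved this under regularity assumptions
on $V^G$, see also \cite{MT}. Kirillov \cite{Ki} and McRae \cite{M2}
gave categorical versions, assuming that a suitable tensor category
of $V^G$-modules exists. For groups of positive dimension, the
decomposition of $V$ itself is due to Dong, Li and Mason \cite{DLM}
and to Kac and Radul \cite{KR2}. McRae \cite{M1} showed that its
summands have the fusion rules of $G$, again provided that they lie
in a vertex tensor category. The general constructions of such
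categories require cofiniteness conditions, cf.~\cite{HLZ,H2}.
Modules lying outside $V$ have been studied one algebra at a time,
e.g.\ in \cite{FKRW,W,A,L}. We know of no general result about them
when $\dim G>0$.

The obstacle is one of convergence. A $V^G$-module assigns
correlation functions to the fields of $V$, but only as formal series
near the diagonal. To see a twisted module one has to continue these
series around the origin. For $\dim G>0$ the irreducible modules
typically come in continuous families and have nontrivial extensions,
so the methods of rational conformal field theory do not apply.

In this paper we solve the problem for every simple vertex operator
superalgebra $V$, every reductive group $G$, and all {\em quasifinite}
modules, by which we mean modules with finitely many independent
states below any given energy. Our results are as follows.
\begin{itemize}
\item Taking $G$-invariants gives an equivalence between equivariant
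families of twisted $V$-modules over $G$ with quasifinite invariants,
and quasifinite $V^G$-modules (Theorem~\ref{th_equiv}).
\item Each irreducible quasifinite $V^G$-module lies in an
irreducible $g$-twisted $V$-module, and determines the conjugacy
class of $g$ (Theorem~\ref{th_irr}). Twisted modules with logarithms
cannot be avoided (Remark~\ref{rem_log}).
\item Fusion with a summand of $V$ corresponds to tensoring with a
representation of $G$ (Theorem~\ref{th_fusion}). In particular the
summands of $V$ always have the fusion rules of $G$.
\end{itemize}

The main idea comes from the quasifiniteness criterion of Kac and
Radul \cite{KR1}, which was extended to the super circle in
\cite{AFMO,CW}. There, the finite dimension of one graded subspace
forces the generating function of the highest weight to satisfy a
differential equation. Their argument uses the commutation relations
of differential operators. We replace these relations by an identity
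valid in any orbifold, which writes one invariant pair of fields in
terms of products of two such pairs.

In Section~\ref{sect_setup} we introduce monodromic modules and the
dual bases on which this identity rests. In Section~\ref{sect_mono}
we show that a monodromic module is a family of twisted modules over
$G$. The argument is modeled on differential Galois theory, and is
parallel to the use of duality morphisms in \cite{Ki,M2}.
Section~\ref{sect_corr} is the heart of the paper: we prove that the
formal correlation functions have quasipolynomial numerators, and we
bound their exponents uniformly. In Section~\ref{sect_ind} we build
$V$-modules out of these functions, in the manner of Li's regular
representation \cite{Li2} and of the tensor product construction in
\cite{HLZ}. Fusion rules are treated in Section~\ref{sect_fusion},
and the two problems of Cheng and Wang in Section~\ref{sect_super}.
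The last section lists some questions that remain.

{\bf Notation.} We work over $\C$, and write $\N=\{1,2,\dots\}$ and
$\Z_+=\N\cup\{0\}$. Modules and submodules are $\Z_2$-graded, and
homomorphisms and intertwining operators are even. A homogeneous
vector $v$ has a parity $|v|$ and a weight $h_v$. Representations of
algebraic groups are rational, and $\OO(G)$ is the algebra of regular
functions on $G$. For standard facts on vertex algebras see \cite{K}.

\section{Monodromic modules and dual bases}\label{sect_setup}

This section fixes the setting and collects three lemmas needed
throughout.

\subsection{Orbifolds and covariants}

Let $V=\bigoplus_{h\in\hf\Z}V_h$ be a vertex operator superalgebra,
with $\dim V_h<\infty$ and $V_h=0$ for $h<h_{\min}$. No relation
between parity and weight is required. We assume that $V$ is simple,
i.e.\ irreducible as a module over itself. Let $G$ be a reductive
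algebraic group, possibly disconnected, acting faithfully on $V$ by
automorphisms which fix the conformal vector. Compact groups are
included by complexification. We put
$$A=V^G,$$
and denote by $\pi$ the projection of any $G$-module onto its
invariants.

An $A$-module means a weak module. It is {\em quasifinite} if it is
the direct sum of its generalized $L_0$-eigenspaces $M_h$ and
$$\dim\bigoplus_{\re h\le c}M_h<\infty\quad\text{for every real }c.$$
Every irreducible ordinary module is quasifinite. We set
$M'=\bigoplus_hM_h^*$.

For a finite-dimensional $G$-module $E$, regarded as purely even, let
$$V_E=(E\otimes V)^G.$$
This is a quasifinite $A$-module, and $V=\bigoplus_EE^*\otimes V_E$
with $E$ running over the irreducible $G$-modules. Elements of $V_E$
are called {\em covariants}. We write $u_i$ for the components of
$u\in V_E$ in a basis of $E$, and $\bar u_i$ for the components of
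$\bar u\in V_{E^*}$ in the dual basis. Then
$\sum_i(\bar u_i)_{(n)}u_i\in A$ for all $n\in\Z$. Every homogeneous
vector of $V$ is a component of a homogeneous covariant.

\subsection{Multivalued fields}

A {\em $z$-monomial} is an expression $z^\alpha(\log z)^j$ with
$\alpha\in\C$ and $j\in\Z_+$. A set of $z$-monomials is {\em
left-finite} if, for each real $c$, only finitely many of its members
have $\re\alpha\le c$. For a superspace $W$, let $W\{z\}$ be the
space of series with coefficients in $W$ whose monomials form a
left-finite set. The monodromy operator $T$ acts on it by
$$z^\alpha\mapsto e^{2\pi\mathrm i\alpha}z^\alpha,\qquad
\log z\mapsto\log z+2\pi\mathrm i.$$
Its fixed space is $W((z))$.

Let $W\{z,y\}$ consist of the series in two variables whose
$z$-monomials and $y$-monomials both form left-finite sets. Such a
series can be differentiated and restricted to $z=y$. It therefore
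has a Taylor expansion in $W\{y\}[[z-y]]$.

A {\em field} is a linear map $a(z):W\to W\{z\}$. Two fields are {\em
local} if their supercommutator satisfies $(z-y)^N[a(z),b(y)]=0$ for
some $N$. In that case $(z-y)^Na(z)b(y)w\in W\{z,y\}$ for all $w$. We
define fields $a_{(n)}b$ by writing the Taylor expansion of this
series as
\begin{equation}\label{eq_nth}
\sum_{n<N}(z-y)^{N-n-1}(a_{(n)}b)(y)w,
\end{equation}
and we put $a_{(n)}b=0$ for $n\ge N$.

\begin{lem}\label{lem_taylor}
Let $a_j,b_j$ be finitely many local pairs of fields on $W$, let
$\eta_j$ be linear maps from $W$ to a space $U$, and let $w\in W$. If
$\sum_j\eta_j((a_j)_{(n)}b_j)(y)w=0$ for all $n$, then
$\sum_j\eta_ja_j(z)b_j(y)w=0$.
\end{lem}

\begin{proof}
For large $N$, the series $(z-y)^N\sum_j\eta_ja_j(z)b_j(y)w$ lies in
$U\{z,y\}$ and has zero Taylor expansion. Group its terms by the sum
of the exponents of $z$ and $y$. Each group has zero Taylor
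expansion. It is also a finite sum, hence an analytic function of
$\log z$ and $\log y$, so it vanishes. Finally, $z-y$ is invertible
on $(U\{z\})\{y\}$, with inverse $\sum_{r\ge0}y^rz^{-r-1}$.
\end{proof}

A {\em multivalued $V$-module} is a superspace $W$ with an even
linear map $v\mapsto Y(v,z)$ from $V$ to a space of pairwise local
fields, which sends $\one$ to the identity and preserves all $n$-th
products. We call it {\em monodromic} if $TY(a,z)=Y(a,z)$ for all
$a\in A$. We call it {\em $g$-twisted}, for $g\in G$, if
$$TY(gv,z)=Y(v,z)\quad\text{for all }v\in V.$$
Up to replacing $g$ by $g^{-1}$, the latter is Bakalov's definition
\cite{B} of the logarithmic twisted modules introduced by Huang
\cite{H1}. For $g$ of finite order it is the usual notion of a weak
twisted module, cf.~\cite{Li1}. Modules with fractional powers and no
prescribed automorphism were considered by Tanabe \cite{T}.

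Twisted modules are monodromic. In a monodromic module, the usual
Jacobi identity holds for $Y(a,z)$ and $Y(v,y)$ whenever $a\in A$. To
see this, multiply the three-term delta function identity by
$(z-y)^NY(a,z)Y(v,y)w$ and use \eqref{eq_nth}. In particular a
monodromic module is an $A$-module. We also have
$Y(L_{-1}v,z)=\partial_zY(v,z)$, because $L_{-1}v=v_{(-2)}\one$.

\begin{lem}\label{lem_span}
Let $\Gamma$ be a $\Z_2$-graded subspace of a multivalued module $W$.
\begin{enumerate}
\item The submodule generated by $\Gamma$ is spanned by the
coefficients of the series $Y(v,z)w$ with $v\in V$ and $w\in\Gamma$.
\item If $Y(a,z)\Gamma\subset W((z))$ for all $a\in A$, then this
submodule is monodromic.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S$ be the span in (1). Lemma~\ref{lem_taylor}, applied to the
map $W\to W/S$, shows that the coefficients of $Y(u,z)Y(v,y)w$ lie in
$S$. This proves (1). In the situation of (2), locality shows that
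$(z-y)^NY(a,z)Y(v,y)w$ involves only integral powers of $z$ and no
$\log z$. This remains so after dividing by $(z-y)^N$.
\end{proof}

\subsection{Dual bases}

The next lemma is a form of the density arguments in \cite{DLM,KR2}.
It is the counterpart of the dual bases in a Galois extension of
commutative rings.

\begin{lem}\label{lem_dual}
For each finite-dimensional $G$-module $E$ there are finitely many
integers $n_k$ and homogeneous covariants $u^k\in V_E$,
$\bar u^k\in V_{E^*}$, with $|u^k|=|\bar u^k|$, such that
\begin{equation}\label{eq_dual}
\sum_k(u^k_i)_{(n_k)}\bar u^k_j=\delta_{ij}\one
\quad\text{for all }i,j.
\end{equation}
\end{lem}

\begin{proof}
Let $w_1,\dots,w_r\in V$ be linearly independent and of equal parity.
Then $(w_1,\dots,w_r)$ generates the $V$-module $V^{\oplus r}$.
Indeed, a proper submodule is killed by a nonzero homomorphism
$V^{\oplus r}\to V$, and such a map is given by $r$ scalars.

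We may assume that $E$ is irreducible. Suppose first that there is a
nonzero homogeneous $\bar u\in V_{E^*}$. Its components are linearly
independent. By the previous paragraph and Lemma~\ref{lem_span}(1),
we can solve \eqref{eq_dual} with all $\bar u^k=\bar u$ and with
$u^k\in E\otimes V$. Both $\bar u$ and the right-hand side are
$G$-invariant, so we may replace $u^k$ by $\pi(u^k)$. We then keep
only the homogeneous part of $u^k$ which contributes to even vectors
of weight zero.

It remains to see that every irreducible $G$-module occurs in $V$.
We have just shown that those which occur are closed under duality.
Next, let $b_1,\dots,b_r\in V$ have equal parity. By locality, the
solutions $(w_1,\dots,w_r)$ of $\sum_iY(b_i,z)w_i=0$ form a submodule
of $V^{\oplus r}$. If it contains a generator, then all $b_i$ vanish.
Hence $b\otimes w\mapsto Y(b,z)w$ embeds the tensor product of any two
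homogeneous $G$-submodules of $V$ into $V((z))$, and all constituents
of this tensor product occur in $V$. As $G$ is reductive and acts
faithfully, the claim follows.
\end{proof}

\section{Monodromy and invariants}\label{sect_mono}

Here we draw two consequences of \eqref{eq_dual}. For $u\in V_E$ we
regard $Y(u,z)$ as a map $W\to(E\otimes W)\{z\}$.

\subsection{The action of $\OO(G)$}

Let $\gamma_E\in\End E\otimes\OO(G)$ be the matrix of the
representation $E$. The following proposition says that a monodromic
module is a quasi-coherent sheaf on $G$ whose fiber at $g$ is a
$g$-twisted module.

\begin{prop}\label{prop_mono}
On a monodromic module $W$ there is a unique action of the algebra
$\OO(G)$ by module endomorphisms such that
\begin{equation}\label{eq_mono}
TY(u,z)=\gamma_E\,Y(u,z)\quad\text{for all $E$ and all }u\in V_E.
\end{equation}
Homomorphisms of monodromic modules commute with this action. The
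module $W$ is $g$-twisted if and only if $\OO(G)$ acts by evaluation
at $g$. Every irreducible monodromic module is $g$-twisted for some
$g\in G$.
\end{prop}

\begin{proof}
We first record a cancellation rule. If linear maps $\eta_i$ defined
on $W$ satisfy $\sum_i\eta_iY(u_i,z)=0$ for all $u\in V_E$, then all
$\eta_i$ vanish. For this, take $u=u^k$, compose on the right with
$Y(\bar u^k_j,y)$, pass to the $n_k$-th product, and sum over $k$.
The rule gives the uniqueness.

Put $\tY(v,z)=TY(v,z)$. This is a second module structure on $W$. It
agrees with $Y$ on $A$, and its fields are local with those of $Y$.
For $\bar u\in V_{E^*}$ and $v\in V_E$, Lemma~\ref{lem_taylor} gives
\begin{equation}\label{eq_pairT}
\sum_jY(\bar u_j,y)Y(v_j,z)=\sum_j\tY(\bar u_j,y)\tY(v_j,z).
\end{equation}
Define even fields
\begin{equation}\label{eq_gij}
g_{ij}(y)=\sum_k\bigl(\tY(u^k_i)_{(n_k)}Y(\bar u^k_j)\bigr)(y).
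\end{equation}
By \eqref{eq_pairT} and \eqref{eq_dual},
\begin{equation}\label{eq_gY}
\sum_jg_{ij}(y)Y(v_j,z)=\tY(v_i,z)\quad\text{for all }v\in V_E.
\end{equation}
The right-hand side does not involve $y$. By cancellation, each
$g_{ij}(y)$ is a constant operator $g_{ij}$. For $b\in V$, locality
and \eqref{eq_gY} give
$$(x-z)^N\sum_j[Y(b,x),g_{ij}]\,Y(v_j,z)w=0\qquad(N\gg0).$$
Dividing by $(x-z)^N$ in $(W\{x\})\{z\}$ and cancelling, we see that
$g_{ij}$ is a module endomorphism. By \eqref{eq_gij} it commutes with
all module homomorphisms. So the entries of all the matrices
$g_E=(g_{ij})$ generate a commutative algebra $\mathcal Z$.

Cancellation shows that $g_E$ is natural in $E$ and that $g_\C=1$.
For $u\in V_E$ and $v\in V_F$ we have
$$(g_E\otimes g_F)Y(u,z)Y(v,y)=\tY(u,z)\tY(v,y)
=g_{E\otimes F}Y(u,z)Y(v,y).$$
The second equality follows from Lemma~\ref{lem_taylor}, since
$u_{(n)}v\in V_{E\otimes F}$. Cancelling twice gives
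$g_{E\otimes F}=g_E\otimes g_F$. By Tannaka duality
\cite[Proposition~2.8]{DM}, a natural and multiplicative family
$g_E\in\End E\otimes\mathcal Z$ with $g_\C=1$ is the image of the
family $\gamma_E$ under an algebra homomorphism
$\OO(G)\to\mathcal Z$. This proves \eqref{eq_mono}.

The criterion for being $g$-twisted follows from uniqueness, because
$(g\otimes1)u=(1\otimes g^{-1})u$ for $u\in V_E$. An irreducible
module has countable dimension by Lemma~\ref{lem_span}(1). Its
endomorphisms are therefore scalars, so $\OO(G)$ acts by evaluation
at a point.
\end{proof}

\subsection{Equivariant modules}

Let $H\subset G$ be a closed subgroup. A monodromic module $W$ is
{\em $H$-equivariant} if it carries a representation of $H$ with
$hY(v,z)h^{-1}=Y(hv,z)$. When $H=G$ we just say {\em equivariant}. By
uniqueness in Proposition~\ref{prop_mono}, the action of $\OO(G)$ on
an equivariant module is compatible with the conjugation action of
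$G$ on itself.

\begin{prop}\label{prop_inv}
Let $W$ be an equivariant module. Taking invariants is a bijection
from the $G$-stable submodules of $W$ to the $A$-submodules of $W^G$.
In particular $W^G$ generates $W$. The functor $W\mapsto W^G$ from
equivariant modules to $A$-modules is exact and fully faithful.
\end{prop}

\begin{proof}
Exactness holds because $G$ is reductive. We claim that $W^G=0$
implies $W=0$. Let $(w_j)\in(E\otimes W)^G$. The coefficients of
$\sum_jY(\bar u^k_j,y)w_j$ are invariant, hence zero. Apply
$Y(u^k_i,z)$, take the $n_k$-th product and sum over $k$. By
\eqref{eq_dual} the result is $w_i$, so $w_i=0$. This proves the
claim. By exactness, every equivariant module is generated by its
invariants.

Let $\Gamma\subset W^G$ be an $A$-submodule, and let
$\langle\Gamma\rangle$ be the submodule of $W$ which it generates.
For $w\in\Gamma$ we have $\pi(Y(v,z)w)=Y(\pi v,z)w$. So
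$\langle\Gamma\rangle^G=\Gamma$ by Lemma~\ref{lem_span}(1), and the
bijection follows.

Now let $\Gamma\subset W_1^G\oplus W_2^G$ be the graph of an
$A$-homomorphism. The projection $\langle\Gamma\rangle\to W_1$ is
bijective on invariants, so its kernel and cokernel vanish. Thus
$\langle\Gamma\rangle$ is the graph of an equivariant homomorphism
$W_1\to W_2$ extending the given one. It is unique since $W_1^G$
generates $W_1$.
\end{proof}

For a monodromic module $U$, the space $\OO(G)\otimes U$ of regular
functions $f:G\to U$ is an equivariant module under
\begin{equation}\label{eq_coind}
(Y(v,z)f)(h)=Y(hv,z)f(h),\qquad(kf)(h)=f(hk).
\end{equation}
Its invariants are the constant functions, and evaluation at $1$ is
a homomorphism to $U$. This gives the following.

\begin{cor}\label{cor_univ}
If $W$ is equivariant and $U$ is monodromic, then every
$A$-homomorphism $W^G\to U$ extends uniquely to a homomorphism
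$W\to U$.
\end{cor}

\section{Correlation functions of quasifinite modules}
\label{sect_corr}

We now show that quasifiniteness forces the formal correlation
functions of $V$ to have the shape they would have in a twisted
module.

\subsection{Regular functionals}

For homogeneous $u,v\in V$, let $N(u,v)$ be the least element of
$\Z_+$ which is at least $h_u+h_v-h_{\min}$. Then $u_{(n)}v=0$ for
$n\ge N(u,v)$. This number depends only on the weights, so it is
defined for homogeneous covariants too.

A {\em word} is an expression $\vv=v^1(z_1)\cdots v^n(z_n)$ with
homogeneous $v^a\in V$ and $n\ge0$. Put $\zz=(z_1,\dots,z_n)$ and
$d(\vv)=\prod_{a<b}(z_a-z_b)^{N(v^a,v^b)}$. By locality,
\begin{equation}\label{eq_wI}
d(\vv)\,Y(v^1,z_1-1)\cdots Y(v^n,z_n-1)\one
=\sum_{I\in\Z_+^n}w_I\,(\zz-1)^I
\end{equation}
is a power series, with homogeneous coefficients $w_I\in V$. Let
$[\vv]$ be the fraction with this numerator and with denominator
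$d(\vv)$. It is supersymmetric in the letters of $\vv$. Its expansion
when two variables come together is given by the operator product
expansion in $V$.

Let $X$ be a superspace and $\phi\in(X\otimes V)^*$. For $\xi\in X$
we define the {\em correlation function} and its {\em numerator} by
$$\cf\xi\vv\phi=\phi(\xi\otimes[\vv]),\qquad
\num\xi\vv\phi=d(\vv)\cf\xi\vv\phi\in\C[[\zz-1]].$$

A {\em quasipolynomial} in $\zz$ is a finite linear combination of
products of $z_a$-monomials. We identify it with its Taylor series at
$z_1=\dots=z_n=1$, where $\log1=0$. A power series is a
quasipolynomial if and only if, for each $a$, it is killed by a
nonzero polynomial in $z_a\partial_{z_a}$. We call $\phi$ {\em
regular} if the following two conditions hold.
\begin{itemize}
\item[(R1)] All numerators $\num\xi\vv\phi$ are quasipolynomials.
\item[(R2)] For each homogeneous $v\in V$ there is a left-finite set
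$S(v,\phi)$ containing the $z$-monomials of $\num\xi{\vv\,v(z)}\phi$
for all $\xi$ and all words $\vv$.
\end{itemize}

Let $M^1,M^2$ and $L$ be quasifinite $A$-modules. We denote by
$\mathcal I(M^2;L,M^1)$ the space of logarithmic intertwining
operators \cite{HLZ}. These are the maps
$\mathcal Y(\cdot,z):L\otimes M^1\to M^2\{z\}$ satisfying the Jacobi
identity and the $L_{-1}$-derivative property. Their matrix
coefficients are quasipolynomials, and so can be evaluated at $z=1$.
Given $\mathcal Y\in\mathcal I(M^2;V,M^1)$ and $m\in M^1$, we take
$X=(M^2)'$ and define
\begin{equation}\label{eq_phim}
\phi_m(\xi\otimes v)=\langle\xi,\mathcal Y(v,1)m\rangle.
\end{equation}

\begin{thm}\label{th_reg}
The functional $\phi_m$ is regular for every
$\mathcal Y\in\mathcal I(M^2;V,M^1)$ and every $m\in M^1$.
\end{thm}

The proof occupies the next three subsections. We may take $m$ and
$\xi$ homogeneous, and we write $m$ for $\phi_m$ inside correlation
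functions. Two properties of $\mathcal Y$ will be used. The
derivative property gives
\begin{equation}\label{eq_onept}
\cf\xi{v(z)}m=\langle\xi,\mathcal Y(v,z)m\rangle.
\end{equation}
The Jacobi identity says that, for homogeneous $a\in A$ and $w\in V$,
the series
\begin{equation}\label{eq_ward}
\begin{gathered}
\cf\xi{w(1)a(z)}m,\qquad\cf\xi{w(1)}{Y(a,z)m},\\
(-1)^{|a||w|}\cf{\xi\circ Y(a,z)}{w(1)}m
\end{gathered}
\end{equation}
are the expansions at $z=1$, $0$ and $\infty$ of one element of
$\C[z^{\pm1},(z-1)^{-1}]$.

\subsection{Invariant pairs of fields}

Let $\bar u\in V_{E^*}$ and $v\in V_E$ be homogeneous, and let
$N=N(\bar u,v)$. For $r\in\Z_+$ put
$$a_r=\sum_j(\bar u_j)_{(N-r-1)}v_j\in A.$$
This vector has weight $\kappa+r$, where $\kappa=h_{\bar u}+h_v-N$.
We use variables $t$ and $z$, and set $q=t/z$. On any $A$-module
define
\begin{equation}\label{eq_B}
B^{\bar u,v}(t,z)=\sum_{r\ge0}(q-1)^rz^r\,Y(a_r,z)
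=\sum_{p\in\Z}B_p(q)z^p.
\end{equation}
Here $B_p(q)$ is a power series in $q-1$, and all its coefficients
raise weights by $\kappa+p$. By quasifiniteness,
\begin{equation}\label{eq_Bfin}
\begin{gathered}
B_p(q)m=0\quad(p\ll0),\qquad\xi\circ B_p(q)=0\quad(p\gg0),\\
B_p(q)m\in M^1\otimes\C[[q-1]].
\end{gathered}
\end{equation}
All tensor products in this section are algebraic, not completed.

\begin{lem}\label{lem_pair}
Let $R=\prod_a(z_a-t)^{N(v^a,\bar u)}(z_a-z)^{N(v^a,v)}$. Then
\begin{equation}\label{eq_pair}
\sum_j\num\xi{\vv\,\bar u_j(t)v_j(z)}m
=R\,\num\xi\vv{B^{\bar u,v}(t,z)m}.
\end{equation}
More precisely, after putting $t=qz$ and collecting powers of $z$,
the right-hand side lies in
$\C[[\zz-1]]\otimes\C[[q-1]]\otimes\C[z^{\pm1}]$, and the left-hand
side is its Taylor series at $z=1$.
\end{lem}

\begin{proof}
By locality and associativity in $V$, the left-hand side equals
$$R\sum_{I,r}(\zz-1)^I(q-1)^rz^r\,\cf\xi{w_I(1)a_r(z)}m$$
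in $\C((z-1))[[\zz-1,q-1]]$, with $w_I$ as in \eqref{eq_wI}. Consider
the coefficient of a monomial in $\zz-1$ and $q-1$. It is a finite
sum, so by \eqref{eq_ward} it lies in $\C[z^{\pm1},(z-1)^{-1}]$. It
has no pole at $z=1$, since a numerator is a power series. It is thus
a Laurent polynomial, and equals its own expansions at $0$ and at
$\infty$.

The expansions at $0$ make up the right-hand side of \eqref{eq_pair}.
Those at $\infty$ make up
$\pm R\,\num{\xi\circ B^{\bar u,v}(t,z)}\vv m$. By \eqref{eq_Bfin},
the powers of $z$ are bounded below in the first series and above in
the second. Hence only finitely many occur. The last part of
\eqref{eq_Bfin} shows that the coefficient of each power lies in
$\C[[\zz-1]]\otimes\C[[q-1]]$.
\end{proof}

Dual bases allow us to make an arbitrary field part of an invariant
pair. Fix $u^k,\bar u^k,n_k$ as in Lemma~\ref{lem_dual}. For a
component $v_i$ of $v$, set
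\begin{equation}\label{eq_PQ}
P=\num\xi{\vv\,v_i(z)}m,\qquad
Q_k=\sum_j\num\xi{\vv\,u^k_i(y)\bar u^k_j(t)v_j(z)}m.
\end{equation}

\begin{lem}\label{lem_insert}
There are $K\in\N$ and finitely many polynomials
$c_{kr}\in\C[\zz,t,z]$ such that
\begin{equation}\label{eq_insert}
(t-z)^K\prod_a(t-z_a)^K\cdot P
=\sum_{k,r}c_{kr}\,(\partial_y^rQ_k)\big|_{y=t}.
\end{equation}
They depend only on the $n_k$ and on the weights of
$v^a,v,u^k,\bar u^k$.
\end{lem}

\begin{proof}
Inserting \eqref{eq_dual} at the point $t$ gives
$$[\vv\,v_i(z)]=\sum_{k,j}\Res_{y=t}\,(y-t)^{n_k}
[\vv\,u^k_i(y)\bar u^k_j(t)v_j(z)].$$
Hence $P=\sum_k\Res_{y=t}(y-t)^{n_k}Q_k/D_k$, where $D_k$ is a product
of powers of $z_a-y$, $z_a-t$, $y-t$, $y-z$ and $t-z$. Compute the
residue by the Leibniz rule and clear denominators.
\end{proof}

\subsection{The differential equation}

\begin{lem}\label{lem_R1}
The functional $\phi_m$ satisfies {\rm (R1)}.
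\end{lem}

\begin{proof}
Apply Lemma~\ref{lem_pair} to the word $\vv\,u^k_i(y)$. It shows that
$Q_k$ is a finite sum of products $f(\zz,y)\,e(q)\,z^p$. Use
$\zz,t,q$ as independent variables in \eqref{eq_insert}, so that
$z=t/q$. The right-hand side then lies in $U\otimes\C[[q-1]]$ for a
finite-dimensional subspace $U\subset\C[[\zz-1,t-1]]$. The left-hand
side is
$$(1-q^{-1})^K\,\theta\,P(\zz,t/q),\qquad
\theta=t^K\prod_a(t-z_a)^K.$$
Divide by $(1-q^{-1})^K$ and expand in powers of $\log q$. We obtain
$$\theta\,(t\partial_t)^rP(\zz,t)\in U\quad\text{for all }r\in\Z_+.$$
As $\theta$ is not a zero divisor, the series
$(t\partial_t)^rP(\zz,t)$ are linearly dependent.

Thus every numerator is killed by a nonzero polynomial in
$z\partial_z$, where $z$ is its last variable. By supersymmetry the
same holds for each of its variables.
\end{proof}

\subsection{A uniform bound on the exponents}

For any quasifinite $A$-module $M$, the formula
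\begin{equation}\label{eq_basic}
\mathcal Y_M(v,z)=Y(\pi v,z)
\end{equation}
defines an element of $\mathcal I(M;V,M)$. Apply Lemma~\ref{lem_R1}
to $\mathcal Y_M$, together with Lemma~\ref{lem_pair} for the empty
word. It follows that each $B_p(q)m$ is a quasipolynomial in $q$. So
$B^{\bar u,v}(t,z)m$ is a series in the monomials
\begin{equation}\label{eq_term}
t^\beta(\log t)^{j'}\,z^\alpha(\log z)^j,\qquad\alpha+\beta=p\in\Z.
\end{equation}
We call $p$ the {\em degree} and $\alpha$ the {\em exponent} of such a
monomial. For each $c$, only finitely many monomials of degree at
most $c$ occur. We need the same finiteness for exponents.

\begin{lem}\label{lem_bound}
The $z$-monomials of $B^{\bar u^k,v}(t,z)m$ form a left-finite set for
each $k$.
\end{lem}

\begin{proof}
Consider the finitely many series $B^{\bar w,w}(t,z)m$, where
$\bar w$ is one of the $\bar u^k$, and $w$ is either $v$ or one of the
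$u^k$. By a {\em term} we mean a monomial \eqref{eq_term} occurring in
one of them. We claim that there is a constant $C$ with the following
property. For each term, with data $p,\alpha,j$, there are two terms
with data $p_1,\alpha_1,j_1$ and $p_2,\alpha_2,j_2$ such that $j_1=j$
and
\begin{equation}\label{eq_three}
\alpha-\alpha_1,\qquad\alpha-\alpha_2-p_1,\qquad p-p_1-p_2
\end{equation}
are integers of absolute value at most $C$.

Let the given term occur in $B^{\bar w,w}(s,z)m$, where we have
renamed the first variable. Choose $\xi\in M'$ which does not kill its
coefficient. Apply Lemma~\ref{lem_insert} to $\mathcal Y_M$, the word
$\bar w_i(s)$ and the component $w_i$, and sum over $i$. By
Lemma~\ref{lem_pair}, the sums of the series \eqref{eq_PQ} are
\begin{align*}
P&=\langle\xi,B^{\bar w,w}(s,z)m\rangle,\\
Q_k&=R_k\,\langle\xi,B^{\bar w,u^k}(s,y)B^{\bar u^k,w}(t,z)m\rangle\\
&=\pm R_k\,\langle\xi,B^{\bar u^k,w}(t,z)B^{\bar w,u^k}(s,y)m\rangle.
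\end{align*}
The two expressions for $Q_k$ come from the two orders of the
invariant pairs. The polynomials $R_k$ and $c_{kr}$, and the integer
$K$, do not depend on $\xi$. Write $x\approx x'$ if $x-x'$ is an
integer bounded independently of the given term.

The coefficient of $t^{2K}$ on the left of \eqref{eq_insert} is $P$.
Hence some $Q_k$ contains a monomial with exponents
$\delta',\epsilon',\beta',\alpha'$ in $s,y,t,z$, and with $\log z$ to
the power $j$, such that
$$\delta'\approx p-\alpha,\qquad\epsilon'+\beta'\approx0,\qquad
\alpha'\approx\alpha.$$
The first expression for $Q_k$ shows that $B^{\bar u^k,w}(t,z)m$ has a
term with
$$j_1=j,\qquad\alpha_1\approx\alpha',\qquad p_1\approx\alpha'+\beta'.$$
The second shows that $B^{\bar w,u^k}(s,y)m$ has a term with
$$\alpha_2\approx\epsilon',\qquad p_2\approx\delta'+\epsilon'.$$
Therefore $\alpha_1\approx\alpha$, $\alpha_2+p_1\approx\alpha$ and
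$p_1+p_2\approx p$. The claim is proved.

Choose a real number $\mu$ such that $\re\alpha\ge\mu$ for the finitely
many terms of degree at most $C$. We show that $\re\alpha\ge\mu-C$ for
every term, by induction on the degree. If $p_1\le C$, then
$\re\alpha\ge\re\alpha_1-C\ge\mu-C$. If $p_1>C$, then
\eqref{eq_three} gives $p_2<p$ and $\re\alpha>\re\alpha_2$, and the
induction hypothesis applies.

Finally, suppose that $\re\alpha\le c$. Then
$$p_1\le\re\alpha-\re\alpha_2+C\le c-\mu+2C.$$
This leaves finitely many possibilities for $(\alpha_1,j_1)$, and so
finitely many for $(\alpha,j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_reg}]
Only (R2) is left. Let $P$ and $Q_k$ be as in \eqref{eq_PQ}, with $\xi$
and $\vv$ arbitrary. Let $S$ be the set of $z$-monomials occurring in
the series $B^{\bar u^k,v}(t,z)m$. It is left-finite by
Lemma~\ref{lem_bound} for $M=M^1$, and so is
$S'=\bigcup_{r\ge0}z^rS$. By Lemma~\ref{lem_pair}, the $z$-monomials
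of $Q_k$ lie in $S'$. Since $P$ is the coefficient of the highest
power of $t$ in \eqref{eq_insert}, its $z$-monomials lie in $S'$ as
well. The set $S'$ does not depend on $\xi$ or $\vv$.
\end{proof}

\section{Induced modules and twisted sectors}\label{sect_ind}

We turn regular functionals into $V$-modules, and then derive our
description of the quasifinite $A$-modules.

\subsection{The module of regular functionals}

Let $\RR(X)$ be the superspace of regular functionals on
$X\otimes V$. Denote by $\iota_z$ the expansion in increasing powers
of $z$. For $\phi\in\RR(X)$ define $Y(v,z)\phi$ by
$$(Y(v,z)\phi)(\xi\otimes w)=\iota_z\cf\xi{w(1)v(z)}\phi.$$
By (R1), the function being expanded is a quasipolynomial divided by
a power of $1-z$. By (R2), we have $Y(v,z)\phi\in(X\otimes V)^*\{z\}$.

\begin{prop}\label{prop_R}
These fields make $\RR(X)$ a multivalued $V$-module. In the situation
of Theorem~\ref{th_reg}, the functionals $\phi_m$ generate a
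monodromic submodule, and $m\mapsto\phi_m$ is an $A$-homomorphism.
\end{prop}

\begin{proof}
For any word $\vv$ we have
\begin{equation}\label{eq_act}
\num\xi\vv{Y(v,z)\phi}
=\iota_z\,\frac{\num\xi{\vv\,v(z)}\phi}{\prod_a(z_a-z)^{N(v^a,v)}}.
\end{equation}
Indeed, the Taylor coefficients of the fraction at $\zz=1$ are the
functions $\cf\xi{w_I(1)v(z)}\phi$, and taking them commutes with
$\iota_z$.

Let $\phi'$ be the coefficient of $z^\alpha(\log z)^j$ in
$Y(v,z)\phi$. By \eqref{eq_act} it satisfies (R1). Let $\mu$ be a lower
bound for the real parts of the exponents in $S(v,\phi)$. The
$z_n$-monomials of $\num\xi\vv{\phi'}$ lie in the sets
$$z_n^{-N(v^n,v)-r}\,S(v^n,\phi),\qquad
r\in\Z_+,\quad r\le\re\alpha-\mu.$$
So $\phi'$ satisfies (R2), and $Y(v,z)$ is a field on $\RR(X)$.

By \eqref{eq_act}, the series
$(z-y)^{N(u,v)}(Y(u,z)Y(v,y)\phi)(\xi\otimes w)$ equals
$$\num\xi{w(1)u(z)v(y)}\phi\,(1-z)^{-N(w,u)}(1-y)^{-N(w,v)},$$
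with the last two factors expanded as power series in $z$ and $y$.
Supersymmetry of correlation functions now gives locality. Taylor
expansion at $z=y$ commutes with the expansion of these two factors.
The operator product expansion in $V$ therefore shows that $n$-th
products are preserved. Clearly $Y(\one,z)$ is the identity.

Finally, \eqref{eq_ward} says that $Y(a,z)\phi_m=\phi_{Y(a,z)m}$ for
$a\in A$. The last assertion follows from Lemma~\ref{lem_span}(2).
\end{proof}

\begin{thm}\label{th_equiv}
The functor $W\mapsto W^G$ is an equivalence from the category of
equivariant monodromic $V$-modules $W$ with $W^G$ quasifinite to the
category of quasifinite $V^G$-modules.
\end{thm}

\begin{proof}
The functor is fully faithful by Proposition~\ref{prop_inv}. Let $M$
be a quasifinite $A$-module, and define $\phi_m$ using the operator
$\mathcal Y_M$ of \eqref{eq_basic}. By Theorem~\ref{th_reg} and
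Proposition~\ref{prop_R}, these functionals generate a monodromic
submodule $W\subset\RR(M')$. The $A$-homomorphism $m\mapsto\phi_m$ is
injective, since $\phi_m(\xi\otimes\one)=\langle\xi,m\rangle$.

Let $G$ act on $\RR(M')$ by
$(g\phi)(\xi\otimes v)=\phi(\xi\otimes g^{-1}v)$. Then
$gY(v,z)g^{-1}=Y(gv,z)$, and every $\phi_m$ is fixed. By
Lemma~\ref{lem_span}(1), $W$ is a sum of quotients of the $G$-module
$V$. So the action on $W$ is rational and $W$ is equivariant. By
Proposition~\ref{prop_inv} we have $W^G\cong M$.
\end{proof}

We denote the inverse equivalence by $M\mapsto\Ind M$.

\subsection{Irreducible modules}

Let $Z(g)$ be the centralizer of $g$ in $G$. A {\em twisted sector} is
a pair $(g,U)$, where $U\ne0$ is a $Z(g)$-equivariant $g$-twisted
module with no $Z(g)$-stable submodules other than $0$ and $U$. The
group $G$ acts by conjugation on isomorphism classes of twisted
sectors.

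\begin{thm}\label{th_irr}
\begin{enumerate}
\item Every irreducible quasifinite $V^G$-module $M$ embeds in an
irreducible $g$-twisted $V$-module for some $g\in G$. The conjugacy
class of $g$ is determined by $M$.
\item Up to conjugacy and isomorphism, there is exactly one twisted
sector $(g,U)$ such that $M$ embeds in $U^{Z(g)}$.
\item If $g$ is semisimple, then $U^{Z(g)}$ is an irreducible
$V^G$-module for every twisted sector $(g,U)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By Proposition~\ref{prop_inv}, the module $W=\Ind M$ has no
$G$-stable submodules other than $0$ and $W$. It is generated by any
nonzero homogeneous vector of $M$. By Zorn's lemma it has an
irreducible quotient, and $M$ embeds in this quotient. The quotient is
$g$-twisted for some $g$ by Proposition~\ref{prop_mono}.

Suppose now that $M$ embeds in any $g$-twisted module. Let
$\mm_g\subset\OO(G)$ be the ideal of the point $g$, let $\mathcal C$ be
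the conjugacy class of $g$, and let $J\subset\mm_g$ be the ideal of
its closure. Corollary~\ref{cor_univ} shows that $\mm_gW\ne W$. So
$JW$ is a proper $G$-stable submodule, and $JW=0$. If $M$ also embeds
in a $g'$-twisted module, then $\mm_{g'}W\ne W$ forces
$g'\in\overline{\mathcal C}$. By symmetry the classes of $g$ and $g'$
have the same closure, so they coincide.

(2) We use the standard fact that taking the fiber at $g$ is an
equivalence from $G$-equivariant quasi-coherent sheaves on
$\mathcal C\cong G/Z(g)$ to representations of $Z(g)$. The module $W$
defines an equivariant sheaf on $\overline{\mathcal C}$, in which
$\mathcal C$ is open. Its fiber $U=W/\mm_gW$ is a nonzero
$Z(g)$-equivariant $g$-twisted module, and $M$ embeds in $U^{Z(g)}$.

A $Z(g)$-stable submodule $U_1\subset U$ determines a subsheaf over
$\mathcal C$. The elements of $W$ which restrict to sections of this
subsheaf form the subspace
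$$W_1=\{w\in W\mid hw+\mm_gW\in U_1\text{ for all }h\in G\},$$
and the image of $W_1$ in $U$ is $U_1$. Visibly $W_1$ is a $G$-stable
submodule. Hence $U_1$ is $0$ or $U$, and $(g,U)$ is a twisted sector.

Let $(g',U')$ be another sector whose invariants contain $M$. By (1)
we may assume that $g'=g$. Corollary~\ref{cor_univ} gives a nonzero
homomorphism $W\to U'$, which commutes with $Z(g)$ by uniqueness. It
factors through $U$, and so induces an isomorphism $U\cong U'$.

(3) Inside the module \eqref{eq_coind}, consider the $G$-stable
submodule
\begin{equation}\label{eq_sections}
\widehat U=\{f\mid f(kh)=kf(h)\text{ for all }k\in Z(g),\ h\in G\}.
\end{equation}
We have $\widehat U^G=U^{Z(g)}$. By \eqref{eq_mono}, a function
$F\in\OO(G)$ acts on $\widehat U$ as multiplication by
$h\mapsto F(h^{-1}gh)$. The class $\mathcal C$ is closed, because $g$
is semisimple. So $\widehat U$ is the module of sections of the
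equivariant sheaf with fiber $U$ on the affine variety $\mathcal C$.

A nonzero $G$-stable submodule of $\widehat U$ is stable under
$\OO(G)$, by Proposition~\ref{prop_mono}. Its fiber is a nonzero
$Z(g)$-stable submodule of $U$, hence all of $U$. The submodule is
therefore $\widehat U$. By Proposition~\ref{prop_inv}, $U^{Z(g)}$ is
irreducible.
\end{proof}

\section{Fusion rules}\label{sect_fusion}

Theorem~\ref{th_reg} holds for all intertwining operators, and not
only for \eqref{eq_basic}. This extra generality determines fusion
with the modules $V_E$.

\begin{thm}\label{th_fusion}
Let $M^1$ and $M^2$ be quasifinite $V^G$-modules, and let $E$ be a
finite-dimensional $G$-module. There is a natural isomorphism
$$\Hom_{V^G}\bigl((E\otimes\Ind M^1)^G,M^2\bigr)\cong
\mathcal I(M^2;V_E,M^1).$$
\end{thm}

\begin{proof}
Put $W=\Ind M^1$ and $W_E=(E\otimes W)^G$. For $u\in V_E$ and
$m\in M^1$ we have $Y(u,z)m\in W_E\{z\}$. These series satisfy the
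Jacobi identity and the derivative property, as noted in
Section~\ref{sect_setup}. Composition with them defines a map from
the left-hand side to the right-hand side. Their coefficients span
$W_E$, as one sees by applying $\pi$ to the spanning set of
$E\otimes W$ given by Lemma~\ref{lem_span}(1). So the map is
injective.

Let $\mathcal Y\in\mathcal I(M^2;V_E,M^1)$. The formula
$$\langle e\otimes\xi,\mathcal Y^\sharp(v,z)m\rangle
=\langle\xi,\mathcal Y(\pi(e\otimes v),z)m\rangle,\qquad
e\in E,\ \xi\in(M^2)',$$
defines an element $\mathcal Y^\sharp$ of
$\mathcal I(E^*\otimes M^2;V,M^1)$. By Theorem~\ref{th_reg},
Proposition~\ref{prop_R} and Corollary~\ref{cor_univ}, the associated
map $m\mapsto\phi_m$ extends to a homomorphism
$\Phi:W\to\RR(E\otimes(M^2)')$. Define a linear map $\rho$ from
$E\otimes W$ to the full dual of $(M^2)'$ by
$$\langle\xi,\rho(e\otimes w)\rangle
=\Phi(w)(e\otimes\xi\otimes\one).$$
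By \eqref{eq_onept} we have
$\rho(e\otimes Y(v,z)m)=\mathcal Y(\pi(e\otimes v),z)m$. Thus
$$\rho(Y(u,z)m)=\mathcal Y(u,z)m\quad\text{for }u\in V_E,\ m\in M^1.$$
In particular $\rho$ maps $W_E$ into $M^2$. For $a\in A$, the
commutator formula
$$a_{(n)}Y(u,z)m=(-1)^{|a||u|}Y(u,z)a_{(n)}m
+\sum_{r\ge0}\binom nr z^{n-r}Y(a_{(r)}u,z)m$$
also holds with $\mathcal Y$ in place of $Y$. Hence
$\rho:W_E\to M^2$ is an $A$-homomorphism, and it gives rise to
$\mathcal Y$.
\end{proof}

\begin{cor}\label{cor_fusion}
For finite-dimensional $G$-modules $E,F,E'$ and any quasifinite
$V^G$-module $M$ we have
\begin{align*}
\mathcal I(M;V_E,V_F)&\cong\Hom_{V^G}(V_{E\otimes F},M),\\
\mathcal I(V_{E'};V_E,V_F)&\cong\Hom_G(E\otimes F,E').
\end{align*}
Thus the modules $V_E$ are closed under fusion, and their fusion ring
is the representation ring of $G$.
\end{cor}

\begin{proof}
The module $F\otimes V$ is equivariant with invariants $V_F$, so
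$\Ind V_F=F\otimes V$. This gives the first formula. The second
follows from Proposition~\ref{prop_inv} and $\End_VV=\C$.
\end{proof}

\begin{rem}
Let $M=U^{Z(g)}$ be quasifinite, where $(g,U)$ is a twisted sector
with $g$ semisimple. Then $\Ind M$ is the module \eqref{eq_sections}.
So the fusion of $V_E$ with $M$ is $(E\otimes U)^{Z(g)}$, which
depends only on the restriction of $E$ to $Z(g)$.
\end{rem}

\section{The super $\WW_{1+\infty}$ algebra}\label{sect_super}

We return to the questions of \cite{CW}, and use the conventions of
that paper. Let $\F^{\otimes l}$ be the Fock space of the odd fields
$\psi^{\pm,k}(z)$ and the even fields $\gamma^{\pm,k}(z)$,
$1\le k\le l$, with
$$\psi^{+,k}(z)\psi^{-,k'}(w)\sim\frac{\delta_{kk'}}{z-w},\qquad
\gamma^{+,k}(z)\gamma^{-,k'}(w)\sim\frac{\delta_{kk'}}{z-w}.$$
Give $\psi^+,\psi^-,\gamma^\pm$ the weights $1,0,\hf$. Then
$V=\F^{\otimes l}$ and $G=\GL(l)$ satisfy our assumptions. By
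\cite[Section~8.1]{CW}, see also \cite{CL}, we have $V^G=V_l(\hsd)$,
and the modules $V_E$ with $E$ irreducible are the irreducible
$\hsd$-modules occurring in $\F^{\otimes l}$. The weight gradation is
the principal one, up to sign.

\subsection{The fusion ring}

Corollary~\ref{cor_fusion} proves the conjecture in Problem~5 of
\cite{CW}.

\begin{thm}
The direct sums of irreducible $V_l(\hsd)$-modules occurring in
$\F^{\otimes l}$ are closed under fusion. Their fusion ring is the
representation ring of $\GL(l)$.
\end{thm}

The same corollary applies to any number of copies of the $bc$ and
$\beta\gamma$ fields. It therefore covers $\WW_{1+\infty}$ at central
charge $\pm l$, including the conjecture of \cite{FKRW}, and the
corresponding orbifolds for the super circles $S^{1|N}$.

\subsection{The irreducible modules}

For this algebra the highest weights can be written down. The
argument is a direct one, and combines twisted sectors with a theorem
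of Creutzig and Linshaw. The even generating fields of $V_l(\hsd)$ are
$$J^{0,n}=-\sum_k:\!\psi^{+,k}\partial^n\psi^{-,k}\!:,\qquad
J^{1,n}=\sum_k:\!\gamma^{+,k}\partial^n\gamma^{-,k}\!:\qquad
(n\in\Z_+).$$
Their zero modes commute. As in \cite{CW}, a highest weight $\Lambda$
is recorded by the two series
$$\Delta_a(x)=\sum_{n\ge0}\frac{(e^x-1)^n}{n!}\,\Lambda(J^{a,n}_0),
\qquad a=0,1.$$

\begin{thm}\label{th_super}
Up to parity change, the irreducible quasifinite modules of
$V_l(\hsd)$ are the irreducible highest weight $\hsd$-modules of
central charge $l$ for which there are $s_1,\dots,s_l\in\C$ with
\begin{equation}\label{eq_hw}
\Delta_0(x)=\sum_{k=1}^l\frac{e^{s_kx}-1}{e^x-1},\qquad
\prod_{k=1}^l\Bigl(\frac d{dx}-s_k+1\Bigr)(\Delta_0+\Delta_1)=0.
\end{equation}
They are parametrized by $\C^{2l}$.
\end{thm}

\begin{proof}
By \cite{CL}, the algebra $V_l(\hsd)$ is strongly generated by the
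fields $J^{0,n},J^{1,n}$ with $n<l$, together with $2l$ odd fields of
positive half-integral weight. Its Zhu algebra \cite{KW} is therefore
commutative, with $2l$ generators. Consequently its irreducible
modules with weights bounded below are quasifinite highest weight
modules. They are parametrized by a Zariski closed subset
$\Sigma\subset\C^{2l}$, the coordinates being the first $l$ Taylor
coefficients of $\Delta_0$ and of $\Delta_1$. All further Taylor
coefficients are polynomial functions on $\Sigma$.

The same coordinates identify the solutions of \eqref{eq_hw} with
$\C^{2l}$. Indeed, the first $l$ coefficients of $\Delta_0$ are related
triangularly to the first $l$ power sums of the $s_k$, and those of
$\Delta_0+\Delta_1$ are initial conditions. Again all further
coefficients are polynomials in the coordinates. It is thus enough to
realize a Zariski dense set of solutions by $V_l(\hsd)$-modules.

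The fields $z^{\mp s_k}\psi^{\pm,k}(z)$ and
$z^{\mp s_k}\gamma^{\pm,k}(z)$ make $\F^{\otimes l}$ a module twisted
by a diagonal element of $\GL(l)$, cf.~\cite{B}. For
$\lambda\in\Z_+^l$, the vector
$\prod_k(\gamma^{+,k}_{-1/2})^{\lambda_k}|0\rangle$ is a highest weight
vector for $\hsd$ in this module. Put $w=e^xz$. On a highest weight
vector, the diagonal matrix coefficients of
$z\sum_k\psi^{+,k}(z)\psi^{-,k}(w)$ and
$z\sum_k\gamma^{+,k}(z)\gamma^{-,k}(w)$ are
\begin{equation}\label{eq_two}
\frac l{1-e^x}-\Delta_0(x)\quad\text{and}\quad
\frac l{1-e^x}+\Delta_1(x).
\end{equation}
For our vector they are equal to
$$\sum_k\frac{e^{s_kx}}{1-e^x}\quad\text{and}\quad
\sum_ke^{s_kx}\Bigl(\frac1{1-e^x}-\lambda_ke^{-x}\Bigr).$$
So $\Delta_0$ is as in \eqref{eq_hw}, and
$\Delta_0+\Delta_1=-\sum_k\lambda_ke^{(s_k-1)x}$. Letting the $s_k$ be
distinct and $\lambda$ run over $\Z_+^l$, we obtain a Zariski dense set
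of solutions.
\end{proof}

\begin{rem}\label{rem_log}
Let $l\ge2$, $s_1=s_2=s$ and $\Delta_0+\Delta_1=xe^{(s-1)x}$. Then the
second function in \eqref{eq_two} involves $\log(w/z)$. The fields of
a module twisted by a semisimple element contain no logarithms. Hence
the element $g$ attached to this irreducible module by
Theorem~\ref{th_irr} is not semisimple.
\end{rem}

\begin{rem}
The problems of \cite{CW} also concern the algebras
$V_l({}^{+\pm}\hsd)$, which turn out to be one-dimensional. In the
notation of \cite[Sections 2 and 4]{CW}, an element $t^rF(D)$ of
${}^{+\pm}\sd$ satisfies
$$f_1(j^*)=-f_0(j),\qquad f_+(j^*)=\pm f_+(j),\qquad
f_-(j^*)=\mp f_-(j),$$
where $j^*=-j-r-1$. For a second such element $t^{-r}F'(D)$, the
substitution $j\mapsto j^*$ changes the sign of the cocycle
$\sum_{-r\le j\le-1}\mathrm{Str}(F(j)F'(j+r))$. So the cocycle
vanishes on ${}^{+\pm}\sd$, and the vacuum module has a
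one-dimensional quotient.
\end{rem}

\section{Conclusion and discussion}

We have shown that the quasifinite modules over a reductive orbifold
are the invariants of equivariant families of twisted modules, and
that fusion with the summands of $V$ is tensoring with representations
of $G$. Apart from the simplicity of $V$ and the reductivity of $G$,
the only input was the finite dimension of weight spaces. The
following questions are not settled here.

\begin{enumerate}
\item For non-semisimple $g$, decide which twisted sectors $(g,U)$
have an irreducible quasifinite submodule in $U^{Z(g)}$.

\item Describe the fusion of two modules which both have nontrivial
monodromy. One expects a convolution of equivariant sheaves on $G$.

\item Extend Theorem~\ref{th_equiv} to modules with weights bounded
below and weight spaces of infinite dimension. For arbitrary weak
modules, the element $g$ should be replaced by a $G$-connection on the
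punctured disc, possibly with an irregular singularity.

\item Replace $G$ by an algebraic supergroup. Both the projection
$\pi$ and our proof of Lemma~\ref{lem_dual} are then unavailable in
general.
\end{enumerate}

\end{document}
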